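\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sU}{\mathsf U}
\newcommand{\sW}{\mathsf W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\title{The phase transition for the existence of the maximum likelihood estimator in multinomial logistic regression\\ under Gaussian design}
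\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the maximum likelihood estimator (MLE) exists in logistic regression with $K$ classes, $n$ observations and $d$ Gaussian covariates. For $K=2$ the answer is due to Cover and to Cand\`es and Sur. For every $K$, we prove a sharp transition at a ratio $d/n=\kappa_*$ given by a variational formula over matrices of fixed size. Below $\kappa_*$ the MLE exists and is bounded, above $\kappa_*$ the sample is separated, and both statements fail with exponentially small probability. For uniformly random labels the threshold is explicit: the critical value of $n/d$ is $12/5$ for three classes and is equivalent to $K/(2\log K)$ as $K\to\infty$. In the well-specified model the excess risk is of order $d/n$ throughout the range $d/n<\kappa_*$. The main tool is a non-asymptotic Gaussian comparison theorem for convex problems with a matrix variable, a setting in which the kinematic formula and Gordon's inequality do not apply.
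\end{abstract}

\section{Introduction and problem formulation}

Multinomial logistic regression is the standard model for a categorical response, and its negative log-likelihood is the cross-entropy loss of multiclass classification. When covariates are numerous, the likelihood may have no maximizer. With two classes and a Gaussian design, the ratio of dimension to sample size at which this happens is known exactly \cite{Cover,CS}. With three classes or more, the corresponding theorem has been missing, because the geometric tools behind the binary result handle only one linear predictor.

We approach the problem through the scheme that Lerasle and Roche \cite{LR} carry out for Poisson regression, building on \cite{CS,KB,CLM}. One conditions on the coordinates that carry the signal, so that existence becomes a question about a cone and an independent random subspace. The risk is then controlled by convex localization, with curvature obtained by counting well-behaved observations. One step of this scheme, the kinematic formula, fails for several predictors. We prove a replacement for it and obtain the exact threshold.

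\subsection{Problem setting and main questions}

Let $K\ge2$ and $k=K-1$. Class scores matter only up to a common shift, so we encode them in $\R^k$. Fix vectors $\omega_1,\dots,\omega_K\in\R^k$ with $\ip{\omega_j}{\omega_l}=\mathbf 1_{j=l}-1/K$. They form a regular simplex, with $\sum_j\omega_j=0$ and $\sum_j\omega_j\omega_j^\top=I_k$. For a parameter $\Theta\in\R^{d\times k}$, the model gives to the label $j$ a probability proportional to $\exp\ip{\omega_j}{\Theta^\top x}$. Given i.i.d.\ observations $(x_i,y_i)_{i\le n}$, the MLE $\hat\Theta_n$ is the minimizer, if there is one, of
\[
\hat L_n(\Theta)=\frac1n\sum_{i=1}^n\ell(y_i,\Theta^\top x_i),\qquad \ell(y,z)=\log\sum_{j=1}^K e^{\ip{\omega_j-\omega_y}{z}} .
\]
We write $L=\E\hat L_n$ for the population risk, and ask two questions.
\begin{enumerate}
\item \emph{Existence.} At which value of $d/n$ does the MLE cease to exist?
\item \emph{Performance.} Is its excess risk of order $d/n$ up to that value?
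\end{enumerate}

The first question is geometric. The label $y$ has the largest score exactly when $z$ lies in the cone
\[
\cC_y=\{z\in\R^k:\ip{\omega_y-\omega_j}{z}\ge0\text{ for all }j\}.
\]
The sample is \emph{separated} if some $\Theta\ne0$ satisfies $\Theta^\top x_i\in\cC_{y_i}$ for all $i$. For a design matrix $X$ of full column rank, the MLE exists if and only if the sample is not separated \cite{AA}. We must therefore decide whether the subspace $\{X\Theta\}$ of $\R^{n\times k}$ meets the cone $\prod_i\cC_{y_i}$ outside the origin.

For $k=1$, once the signal coordinates are set aside, the subspace is uniformly distributed and the kinematic formula of \cite{ALMT} settles the matter. For $k\ge2$ the subspace is a product of $k$ copies of one and the same random subspace of $\R^n$, so it is far from uniform. There is also a new phenomenon: a separating matrix may have any rank from $1$ to $k$. For instance, one class may be separable from the others while the others overlap.

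\subsection{Existing results}

\subsubsection{One linear predictor}

Cover \cite{Cover} found the threshold $d/n=1/2$ for random binary labels. Cand\`es and Sur \cite{CS} computed the threshold in binary logistic regression with signal and intercept, and Koriyama and Bellec \cite{KB} extended it to M-estimators in single-index models. Finite-sample guarantees that track the signal strength are proved in \cite{CLM,CM} for binary logistic regression and in \cite{LR} for Poisson regression.

\subsubsection{Several linear predictors}

For random labels the problem is that of the capacity of the Potts perceptron. It was studied by non-rigorous replica and cavity methods in \cite{NR,GK}, and \cite{GK} predicts a growth of order $K/\log K$. The usual rigorous tool, the convex Gaussian min-max theorem \cite{Gordon,TOH}, does not cover the softmax loss; this obstacle is discussed in \cite{TOS}. Penalized multiclass estimators have been analyzed by approximate message passing \cite{Lou}. Tan and Bellec \cite{TB} develop inference for the unpenalized MLE under the assumption that it exists and is bounded.

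The closest work is that of Asgari, Montanari and Saeed \cite{AMS}. Using the Kac--Rice formula, they describe the limit of the multinomial MLE, and they tie the existence of a \emph{bounded} MLE to the solvability of a system of matrix equations. Such a criterion does not distinguish a separated sample from an MLE that exists but diverges, and it is not a formula for the threshold. We know of no previous proof of a sharp separation threshold for any $K\ge3$.

\subsection{Aim of the paper and outline}

We answer both questions for every $K$. Section~\ref{sec:main} states the phase transition, its explicit form for random labels, and the risk bound. Section~\ref{sec:scheme} presents the proof scheme, the comparison theorem and the main lemmas. Section~\ref{sec:disc} discusses the assumptions and what is left open. The lemmas are proved in Appendix~\ref{app:lemmas}, the main theorems in Appendix~\ref{app:main}, and the comparison theorem in Appendix~\ref{app:comp}. Appendix~\ref{app:tech} contains technical estimates.

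\subsection{Notations}

We write $|\cdot|$ for the Euclidean norm, and $\norm{\cdot}$ and $\norm{\cdot}_F$ for the operator and Frobenius norms. If $Z$ has rows $z_i$, then $\norm{Z}_{2,1}=\sum_i|z_i|$, and $Z_I$ is the submatrix of the rows in $I$. For $M\succ0$, we set $|z|_M^2=z^\top Mz$ and write $\dist_M$ for the associated distance. The pseudo-inverse of $A$ is $A^+$. A \emph{standard Gaussian matrix} has i.i.d.\ $\mathcal N(0,1)$ entries.

The letter $C_0$ denotes absolute constants. The letters $c,C$ denote positive constants that may depend on the parameter $\kappa$ of the statement and on the law of the pair $(s,y)$ defined below, but not on $n$ or $d$. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-Ce^{-cn}$. In proving such statements we may assume that $n$ is large.

\section{Main results}\label{sec:main}

\textbf{Assumptions.} The covariate is $x=(s,\tilde x)\in\R^r\times\R^{d-r}$. The integers $K,r$ and the law of $(s,y)$ are fixed.
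\begin{itemize}
\item[(A1)] The vector $\tilde x$ is standard Gaussian and independent of $(s,y)$. The vector $s$ is standard Gaussian, except that its first coordinate may be the constant $1$ (an intercept).
\item[(A2)] Almost surely, $\P(y=j\mid s)>0$ for every $j$.
\end{itemize}
After a rotation of the Gaussian coordinates, the well-specified model satisfies these assumptions with $r\le K$.

Let $g\sim\mathcal N(0,I_k)$ be independent of $(s,y)$. Define
\begin{equation}\label{eq:kappa}
\kappa_*=\inf_{(B,A)\ne0}\ \sup_{M\succ0}\ \frac{\E\,\dist_M^2\big(B^\top s+A^\top g,\ \cC_y\big)}{\tr(AMA^\top)},
\end{equation}
where $B\in\R^{r\times k}$ and $A,M\in\R^{k\times k}$. The ratio is $+\infty$ when $A=0$.

\begin{theorem}[Phase transition for the existence of the MLE]\label{th:main}
We have $0<\kappa_*\le1/2$, and the following holds.
\begin{enumerate}
\item[(i)] If $\kappa<\kappa_*$ and $d\le\kappa n$, then w.o.p.\ $\hat L_n(\Theta)\ge c\norm{\Theta}_F$ for all $\Theta$, the MLE exists and is unique, and $\norm{\hat\Theta_n}_F\le C$.
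\item[(ii)] If $\kappa>\kappa_*$ and $d\ge\kappa n$, then w.o.p.\ the sample is separated and the MLE does not exist.
\end{enumerate}
\end{theorem}

For $K=2$ the matrices $A$ and $M$ are scalars. Coding the label as $Y=\pm1$, formula \eqref{eq:kappa} becomes $\inf_b\E(Y\ip bs+g)_-^2$, which is the threshold of \cite{CS}. For $K\ge3$, the matrix $A$ describes the shape of a candidate separator and may be singular, while $M$ is a Lagrange multiplier. The theorem shows in particular that, away from $\kappa_*$, there is no phase in which the MLE exists but diverges.

\begin{theorem}[Explicit threshold for random labels]\label{th:null}
Suppose that $y$ is uniform and independent of $x$. Then $\kappa_*=\delta_K/(K-1)$, where
\[
\delta_K=\E\min_{t\in\R}\Big[(t-g_1)^2+\sum_{j=2}^K(g_j-t)_+^2\Big]
\]
and $g_1,\dots,g_K$ are i.i.d.\ $\mathcal N(0,1)$. One has $\delta_2=1/2$, $\delta_3=5/6$, and $\delta_K\sim2\log K$ as $K\to\infty$. If $\kappa>\kappa_*$ and $d\ge\kappa n$, then w.o.p.\ some $\Theta$ gives to every $y_i$ a strictly larger score than to all the other labels.
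\end{theorem}

Thus a linear classifier with $K$ classes can store $(K-1)/\delta_K$ random labels per dimension, and no more. This is Cover's theorem for $K=2$.

\begin{theorem}[Behavior of the MLE up to the threshold]\label{th:risk}
Suppose that the model is well-specified, with a parameter $\Theta_*$ whose first $r$ rows are fixed and whose other rows vanish. If $\kappa<\kappa_*$ and $d\le\kappa n$, then for every $t>0$, with probability at least $1-e^{-t}-Ce^{-cn}$,
\[
\norm{\hat\Theta_n-\Theta_*}_F^2\le C\,\frac{d+t}{n}\qquad\text{and}\qquad L(\hat\Theta_n)-L(\Theta_*)\le C\,\frac{d+t}{n}.
\]
\end{theorem}

For a fixed signal, the classical order $d/n$ is therefore reached as soon as $d/n$ stays below the existence threshold.

\section{Proof scheme and main lemmas}\label{sec:scheme}

Throughout this section and Appendices~\ref{app:lemmas} and~\ref{app:main}, the design matrix is split as $X=[S,\tilde X]$, and $\tilde d=d-r$. The matrix $\tilde X$ is independent of $S$ and of the labels.

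\subsection{Convex localization}

The following deterministic lemma is a variant of the localization lemma of \cite{LR}. There, the gradient must be small relative to the localization radius, which costs a constant factor in $n$. We replace that condition by linear growth of the loss, which will hold up to the exact threshold.

\begin{lemma}\label{lem:loc}
Suppose that $\hat L_n(\Theta)\ge c_0\norm{\Theta}_F$ for all $\Theta$, with $c_0>0$, and let $R=\max(\norm{\Theta_*}_F,\,c_0^{-1}\log K)$. Then $\hat L_n$ has a minimizer $\hat\Theta_n$, and $\norm{\hat\Theta_n}_F\le c_0^{-1}\log K$. If moreover $\nabla^2\hat L_n\succeq c_1I$ on the ball $\{\norm{\Theta}_F\le R\}$, with $c_1>0$, then
\[
\norm{\hat\Theta_n-\Theta_*}_F\le c_1^{-1}\norm{\nabla\hat L_n(\Theta_*)}_F .
\]
\end{lemma}

\begin{proof}
The function $\hat L_n$ is coercive and $\hat L_n(0)=\log K$, which gives the first claim. The segment from $\Theta_*$ to $\hat\Theta_n$ lies in the ball. Hence $c_1\norm{\hat\Theta_n-\Theta_*}_F^2\le\ip{\nabla\hat L_n(\hat\Theta_n)-\nabla\hat L_n(\Theta_*)}{\hat\Theta_n-\Theta_*}$, and $\nabla\hat L_n(\hat\Theta_n)=0$.
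\end{proof}

\subsection{A Gaussian comparison theorem for matrix variables}

The next result replaces the kinematic formula. It makes no reference to the statistical model.

\begin{theorem}\label{th:comp}
Let $k\le n$ and $\sqrt n\le d\le n$. Let $X\in\R^{n\times d}$ and $G\in\R^{n\times k}$ be independent standard Gaussian matrices. Let $F:\R^{n\times k}\to\R$ be convex and $1$-Lipschitz for $\norm{\cdot}_F$. Set
\[
\Phi=\min_{\norm W_F\le1}F(XW),\qquad \Psi=\min_{\norm A_F\le1,\ \norm V\le1}F\big((G+\sqrt d\,V)A\big),
\]
where $W\in\R^{d\times k}$, $A\in\R^{k\times k}$ and $V\in\R^{n\times k}$. Then for every $t>0$,
\[
\P\Big(|\Phi-\Psi|>C_0\sqrt k\,\big(n\log(en)\big)^{1/4}+2\sqrt t\Big)\le2e^{-t}.
\]
\end{theorem}

The natural scale of both problems is $\sqrt n$, so the bound is informative for $k=o(\sqrt{n/\log n})$. The function $F$ need not be smooth or a sum over rows. For $k=1$, $\Psi$ is the auxiliary problem of Gordon's method.

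The proof does not compare covariances. We explore $X$ through about $\sqrt n$ adaptive products. On the explored subspace, $X$ is a Gaussian matrix plus $\sqrt d$ times an isometry, up to a small error. Subgradient descent nearly reaches $\Phi$ inside such a subspace, which gives one inequality. For the other, we solve the auxiliary problem repeatedly, use each solution as the next query, and average. The average telescopes, so no convergence of the iterates is needed.

The conditioning technique comes from Bolthausen \cite{Bol} and Bayati and Montanari \cite{BM1}; see also \cite{Lu}. Analyzing a convex optimum through an iteration whose law is known goes back to \cite{BM2}.

\subsection{The population problem}

The auxiliary problem suggests moving a Gaussian score into the correct cone by a displacement of bounded second moment. Constraints of this form appear in \cite{MZ,AMS}. Write $\zeta=B^\top s+A^\top g$.

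\begin{lemma}\label{lem:dual}
For given $(B,A)$ and $\kappa\ge0$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\E\dist_M^2(\zeta,\cC_y)\le\kappa\tr(AMA^\top)$ for every $M\succ0$.
\item[(b)] Some Borel function $v=v(y,s,g)\in\R^k$ satisfies $\E vv^\top\preceq\kappa I_k$ and $\zeta+A^\top v\in\cC_y$ a.s.
\end{enumerate}
\end{lemma}

Theorem~\ref{th:comp} only yields approximate separators, and a margin is needed to make them exact. A margin between all the classes may be impossible, so we first merge classes into groups.

\begin{definition}\label{def:conf}
A \emph{margin configuration of level $\kappa'$} consists of
\begin{itemize}
\item an equivalence relation $\sim$ on the labels, with at least two groups;
\item matrices $B,A$ whose rows lie in $\cU=\{z:\ip{\omega_j-\omega_l}{z}=0\text{ whenever }j\sim l\}$;
\item a Borel function $v=v(y,s,g)$ with $\E vv^\top\preceq\kappa'I_k$, and a number $\gamma>0$,
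\end{itemize}
such that almost surely $\ip{\omega_y-\omega_l}{\zeta+A^\top v}\ge\gamma$ for all $l\not\sim y$.
\end{definition}

\begin{lemma}\label{lem:merge}
If $\kappa>\kappa_*$, there is a margin configuration of some level $\kappa'<\kappa$.
\end{lemma}

\subsection{The two sides of the threshold}

We use three consequences of the classical singular value bounds. The last two are forms of Kashin's theorem \cite{Kashin}.

\begin{lemma}\label{lem:design}
Let $\kappa\in(0,1)$. There are $\eta,c_*>0$ such that the following hold w.o.p. In (a) and (b), $X$ is a design as in (A1) with $d\le\kappa n$.
\begin{enumerate}
\item[(a)] $\norm X\le4\sqrt n$, and $\norm{X_I\Theta}_F\ge c_*\sqrt n\norm\Theta_F$ for all $\Theta$ and all $I$ with $|I|\ge(1-\eta)n$.
\item[(b)] $\norm{X\Theta}_{2,1}\ge c_*n\norm\Theta_F$ for all $\Theta$.
\item[(c)] If $\tilde X\in\R^{n\times\tilde d}$ is standard Gaussian and $(1-\kappa)n\le\tilde d<n$, then $\norm U_{2,1}\ge c_*\sqrt n\norm U_F$ for every $U$ with $\tilde X^\top U=0$.
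\end{enumerate}
\end{lemma}

\begin{lemma}[Below the threshold]\label{lem:below}
If $\kappa<\min(\kappa_*,1)$ and $d\le\kappa n$, then w.o.p.
\[
\sum_{i=1}^n\dist(\Theta^\top x_i,\cC_{y_i})\ge cn\norm\Theta_F\quad\text{for all }\Theta .
\]
\end{lemma}

\begin{lemma}[Above the threshold]\label{lem:above}
Fix a margin configuration of level $\kappa'<\kappa<1$. If $d\ge\kappa n$, then w.o.p.\ there is a matrix $\Theta$ with rows in $\cU$ such that $\ip{\omega_{y_i}-\omega_l}{\Theta^\top x_i}>0$ for all $i$ and all $l\not\sim y_i$.
\end{lemma}

\subsection{Bounds on the empirical Hessian and gradient}

\begin{lemma}\label{lem:hess}
On the event of Lemma~\ref{lem:design}(a), for every $R>0$ and every $\Theta$ with $\norm\Theta_F\le R$,
\[
\nabla^2\hat L_n(\Theta)\succeq c_*^2K^{-1}e^{-6R/\sqrt\eta}\,I .
\]
\end{lemma}

\begin{lemma}\label{lem:grad}
Suppose that the model is well-specified, and condition on a design with $\norm X\le4\sqrt n$. With probability at least $1-e^{-t}$, we have $\norm{\nabla\hat L_n(\Theta_*)}_F\le8\sqrt{(2dk+t)/n}$.
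\end{lemma}

\section{Discussion of the paper's assumptions}\label{sec:disc}

\subsection{The design assumption}

An invertible linear change of the covariates affects neither existence nor the excess risk. The results thus hold for any invertible covariance, with norms measured after whitening. Gaussianity of $\tilde x$ is used in an essential way in Lemma~\ref{lem:explore}, through rotational invariance. We do not prove universality.

\subsection{The assumptions on the labels}

Theorem~\ref{th:main} does not require a well-specified model. It covers every law of the labels that depends on a fixed number of linear projections and satisfies (A2). Assumption (A2) is used to show that $\kappa_*>0$ and to create a margin in Lemma~\ref{lem:merge}.

The constants $c,C$ come in part from a compactness argument. We therefore do not obtain their dependence on $K$ or on the signal strength, in contrast with \cite{CLM,LR}, nor the width of the critical window. The equivalent $K/(2\log K)$ concerns the limit $K\to\infty$ taken after $n\to\infty$.

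\appendix

\section{Proof of the main lemmas}\label{app:lemmas}

\subsection{The population problem}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
If (b) holds, then $\E\dist_M^2(\zeta,\cC_y)\le\E|A^\top v|_M^2\le\kappa\tr(AMA^\top)$.

Assume (a). Let $\mathcal D$ be the set of square-integrable functions $D$ of $(y,s,g)$ such that $\zeta+D\in\cC_y$ a.s. It is closed, convex, and contains $-\zeta$. Let $\mathcal Q$ be the set of symmetric matrices $Q$ such that $Q\succeq\E DD^\top$ for some $D\in\mathcal D$. For each $w$, the map $D\mapsto\E\ip wD^2$ is convex and weakly lower semicontinuous. Since bounded sequences in $L^2$ have weakly convergent subsequences, $\mathcal Q$ is closed and convex.

Suppose that $\kappa A^\top A\notin\mathcal Q$. Then some symmetric $M$ satisfies $\kappa\tr(MA^\top A)<\inf_{Q\in\mathcal Q}\tr(MQ)$. As $\mathcal Q$ is stable under addition of positive semidefinite matrices, $M\succeq0$. Adding a small multiple of $I_k$, we may take $M\succ0$. The infimum then equals $\E\dist_M^2(\zeta,\cC_y)$, which contradicts (a).

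Hence $\E DD^\top\preceq\kappa A^\top A$ for some $D\in\mathcal D$. This forces $D\in\operatorname{range}(A^\top)$ a.s., and $v=(A^\top)^+D$ satisfies (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Choose $\kappa_1\in(\kappa_*,\kappa)$. By Lemma~\ref{lem:dual}, there are $(B,A)\ne0$ and $v$ with $\E vv^\top\preceq\kappa_1I_k$ and $z:=\zeta+A^\top v\in\cC_y$ a.s. The support $\mathcal S$ of $s$ is an affine subspace that spans $\R^r$. Let
\[
\cV=\operatorname{range}(A^\top),\qquad \cA=B^\top\mathcal S+\cV,
\]
and let $\cA_0$ be the direction space of the affine space $\cA$. Then $\zeta,z\in\cA$. The linear span of $\cA$ contains the rows of $B$ and $A$, so $\cA\neq\{0\}$.

\textbf{First step: the groups.} The polyhedra $\cA_j=\cA\cap\cC_j$ cover $\cA$, and they are nonempty by (A2). Call $j$ \emph{essential} if $\cA_j$ has nonempty interior in $\cA$. The essential cells are closed and have a dense union, so they cover $\cA$.

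For each $j$, take a point in the relative interior of $\cA_j$, and an essential label $\sigma(j)$ whose cell contains it. The function $\ip{\omega_j-\omega_{\sigma(j)}}{\cdot}$ is nonnegative on $\cA_j$ and vanishes at that point. It therefore vanishes on $\cA_j$, and $\cA_j\subset\cA_{\sigma(j)}$. Declare $j\sim l$ when $\ip{\omega_{\sigma(j)}-\omega_{\sigma(l)}}{\cdot}$ vanishes on $\cA$.

There are at least two groups. Otherwise $\cA_{\sigma(1)}=\cA$, so each function $\ip{\omega_{\sigma(1)}-\omega_j}{\cdot}$ is nonnegative on the affine space $\cA$, hence constant. It vanishes on $\cA_j$, so all the scores would coincide on $\cA$. This would give $\cA=\{0\}$.

Let $z^j$ be an interior point of $\cA_{\sigma(j)}$. A nonzero affine function that is nonnegative on an open set is positive there. Therefore
\[
\gamma_0=\min_{j\not\sim l}\ip{\omega_{\sigma(j)}-\omega_{\sigma(l)}}{z^j}>0 .
\]

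\textbf{Second step: the margin.} Let $\cR_j=\cA_0\cap\cC_{\sigma(j)}$ be the recession cone of $\cA_{\sigma(j)}$. We claim that $\cR_j+\cV=\cA_0$. If not, some nonzero $\varphi\in\cA_0$ is orthogonal to $\cV$ and nonnegative on $\cR_j$. Then $\ip\varphi\cdot$ is bounded below on the polyhedron $\cA_{\sigma(j)}$. So $\ip\varphi z=\ip\varphi{B^\top s}$ is bounded below on the event $\{y=j\}$. But this is a nonconstant affine function of the Gaussian coordinates of $s$, and (A2) gives a contradiction.

Take an orthonormal basis $(f_a)$ of $\cA_0$, and $b_a^\pm\in\cV$ with $\pm f_a+b_a^\pm\in\cR_j$. The map
\[
\beta_j(w)=\sum_a\big(\ip w{f_a}_+\,b_a^++\ip w{f_a}_-\,b_a^-\big)\in\cV
\]
is Lipschitz on $\cA_0$ and satisfies $w+\beta_j(w)\in\cR_j$. Put $v^\circ=(A^\top)^+\beta_y(\zeta-z^y)$. It is square-integrable, and $\zeta+A^\top v^\circ\in z^y+\cR_y$. For small $\eps>0$, the function $v_\eps=(1-\eps)v+\eps v^\circ$ satisfies $\E v_\eps v_\eps^\top\preceq\kappa'I_k$ with $\kappa'<\kappa$, and
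\[
\ip{\omega_{\sigma(y)}-\omega_{\sigma(l)}}{\zeta+A^\top v_\eps}\ge\eps\gamma_0\qquad\text{for all }l\not\sim y .
\]

\textbf{Final step: merging.} The matrix $J=\sum_j\omega_j\omega_{\sigma(j)}^\top$ satisfies $\ip{\omega_j-\omega_l}{Jw}=\ip{\omega_{\sigma(j)}-\omega_{\sigma(l)}}{w}$ for all $w$. In particular it maps the span of $\cA$ into $\cU$. Thus $(\sim,BJ^\top,AJ^\top,v_\eps,\eps\gamma_0)$ is a margin configuration of level $\kappa'$.
\end{proof}

\subsection{The two sides of the threshold}

In both proofs, $G\in\R^{n\times k}$ is an independent standard Gaussian matrix with rows $g_i$, and $\zeta_i=B^\top s_i+A^\top g_i$. We apply Theorem~\ref{th:comp} to $\tilde X$ and $G$, conditionally on $S$ and the labels. For any fixed $\eps>0$ and any $2$-Lipschitz convex $F$, it gives $|\Phi-\Psi|\le\eps\sqrt n$ w.o.p.

\begin{proof}[Proof of Lemma~\ref{lem:below}]
Adding independent Gaussian columns strengthens the conclusion, so we may assume that $d=\lfloor\kappa n\rfloor$.

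\textbf{First step: the auxiliary problem.} Let $z_i$ be the rows of $Z=SB+(G+\sqrt{\tilde d}\,V)A$. We show that w.o.p., for all $B,A$ and all $V$ with $\norm V\le1$,
\begin{equation}\label{eq:aux}
\norm Z_F\le5\sqrt n\,\norm{(B,A)}_F\qquad\text{and}\qquad\sum_i\dist(z_i,\cC_{y_i})\ge c_1n\,\norm{(B,A)}_F .
\end{equation}
The first bound follows from Lemma~\ref{lem:design}(a) applied to $[S,G]$.

For the second, fix $(B,A)$ of norm one. Since $\kappa<\kappa_*$, some $M\succ0$ satisfies
\[
\E\dist_M^2(\zeta,\cC_y)>\tau^2:=\kappa\tr(AMA^\top).
\]
When $A=0$, this is \eqref{eq:pos} below. Let $w_i=\min(T,\dist_M(\zeta_i,\cC_{y_i}))$, with $T$ so large that $\E w_i^2>\tau^2$. By Hoeffding's inequality, there is $\tau_1>\tau$ such that $|w|\ge\tau_1\sqrt n$ w.o.p. For every admissible $V$,
\[
\sum_i|z_i-\zeta_i|_M^2=\tilde d\,\norm{VAM^{1/2}}_F^2\le n\tau^2 .
\]
By the triangle and Cauchy--Schwarz inequalities,
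\[
T\sum_i\dist_M(z_i,\cC_{y_i})\ge\sum_iw_i\big(w_i-|z_i-\zeta_i|_M\big)\ge|w|\big(|w|-\tau\sqrt n\big)\ge n\tau_1(\tau_1-\tau).
\]
As $\dist_M\le\norm M^{1/2}\dist$, this proves the second bound at the point $(B,A)$, with a constant depending on that point. By the first bound, $\sum_i\dist(z_i,\cC_{y_i})$ is $5n$-Lipschitz in $(B,A)$, uniformly in $V$. The second bound thus holds, with half the constant, on a deterministic neighborhood of $(B,A)$. A finite cover of the unit sphere and homogeneity give \eqref{eq:aux}.

\textbf{Second step: comparison.} Let $\alpha=\min(1,c_1/5)$, and define
\[
H(Z)=\frac1{\sqrt n}\sum_i\big[\dist(z_i,\cC_{y_i})-\alpha\ip{\omega_{y_i}}{z_i}\big],\qquad F(Z)=\min_{\norm B_F\le1}H(SB+Z).
\]
The function $F$ is convex and $2$-Lipschitz. Since $\sum_i\ip{\omega_{y_i}}{z_i}\le\sqrt n\norm Z_F$, the bounds \eqref{eq:aux} give $\Psi\ge0$. Hence, for any fixed $\eps>0$, w.o.p.
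\begin{equation}\label{eq:H}
H(X\Theta)\ge-\eps\sqrt n\qquad\text{whenever }\norm\Theta_F\le1 .
\end{equation}

\textbf{Final step.} Let $z\in\cC_y$ and $t=\ip{\omega_y}z$. The numbers $b_j=t-\ip{\omega_j}z$ are nonnegative and sum to $Kt$. So $t\ge0$ and $|z|^2=\sum_jb_j^2-Kt^2\le K^2t^2$. Projecting an arbitrary $z$ on $\cC_y$, we deduce
\[
\ip{\omega_y}z\ge|z|/K-2\dist(z,\cC_y).
\]
Insert this in \eqref{eq:H} and use Lemma~\ref{lem:design}(b). For $\norm\Theta_F=1$,
\[
3\sum_i\dist(\Theta^\top x_i,\cC_{y_i})\ge\frac\alpha K\norm{X\Theta}_{2,1}-\eps n\ge\Big(\frac{\alpha c_*}K-\eps\Big)n .
\]
Take $\eps=\alpha c_*/(2K)$ and conclude by homogeneity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:above}]
Discarding columns, we may assume that $d=\lceil\kappa n\rceil$. Fix $\kappa''\in(\kappa',\kappa)$, so that $\kappa''n\le\tilde d<n$ for large $n$. Rescale $(B,A,\gamma)$ so that $\norm A_F\le1$. Let $c_*$ be the constant of Lemma~\ref{lem:design}(c) for $\tilde X$, and let $\eps=\gamma c_*/4$.

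\textbf{First step: an approximate separator.} Let $P$ be the orthogonal projection on $\cU$. Define the nonempty closed convex sets
\[
\mathcal P_j=\{z\in\cU:\ip{\omega_j-\omega_l}z\ge\gamma\text{ for all }l\not\sim j\},
\]
and let $F(Z)$ be the Frobenius distance from $SB+ZP$ to $\prod_i\mathcal P_{y_i}$.

Put $v_i=v(y_i,s_i,g_i)$ and $\bar v_i=v_i\mathbf 1_{|v_i|\le T}$, where $T$ is chosen below. Since $\E\bar v_i\bar v_i^\top\preceq\kappa'I_k$, Hoeffding's inequality applied to each entry gives $\sum_i\bar v_i\bar v_i^\top\preceq\kappa''nI_k$ w.o.p. The matrix $V$ with rows $\bar v_i/\sqrt{\tilde d}$ then has $\norm V\le1$. With this choice of $(A,V)$, the rows with $|v_i|\le T$ contribute nothing to $F$, so
\[
\Psi^2\le\sum_i\dist^2(\zeta_i,\mathcal P_{y_i})\mathbf 1_{|v_i|>T}\le C\sum_i\big(1+|s_i|^2+|g_i|^2\big)\mathbf 1_{|v_i|>T}.
\]
The last summands are i.i.d.\ and sub-exponential, and their mean tends to $0$ as $T\to\infty$. For $T$ large, Bernstein's inequality gives $\Psi\le\eps\sqrt n$ w.o.p. Hence $\Phi\le2\eps\sqrt n$ w.o.p. Stacking $B$ and $WP$ for an optimal $W$, we obtain $\Theta_0$ with
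\[
X\Theta_0=Z+E,\qquad z_i\in\mathcal P_{y_i}\text{ for all }i,\qquad\norm E_F\le2\eps\sqrt n .
\]

\textbf{Second step: an exact separator.} Suppose that the required $\Theta$ does not exist. By Gordan's theorem of the alternative, there are weights $\lambda_{il}\ge0$, indexed by $l\not\sim y_i$ and with sum $\Lambda>0$, such that the matrix $U$ with rows
\[
u_i=P\sum_{l\not\sim y_i}\lambda_{il}(\omega_{y_i}-\omega_l)
\]
satisfies $X^\top U=0$. We have $\norm U_{2,1}\le\sqrt2\Lambda$ and $\ip UZ\ge\gamma\Lambda$. Since $\ip U{X\Theta_0}=0$, Lemma~\ref{lem:design}(c) yields
\[
\gamma\Lambda\le-\ip UE\le2\eps\sqrt n\norm U_F\le\frac{2\sqrt2\,\eps}{c_*}\Lambda=\frac{\gamma\Lambda}{\sqrt2},
\]
a contradiction.
\end{proof}

\subsection{The empirical Hessian and gradient}

Let $p_j(z)$ be the probabilities proportional to $e^{\ip{\omega_j}z}$. They satisfy $p_j(z)\ge K^{-1}e^{-\sqrt2|z|}$. Moreover $w^\top\nabla_z^2\ell(y,z)w=\min_t\sum_jp_j(z)(\ip{\omega_j}w-t)^2$. Hence
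\begin{equation}\label{eq:curv}
K^{-1}e^{-\sqrt2|z|}I_k\preceq\nabla_z^2\ell(y,z)\preceq I_k .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:hess}]
Since $\sum_i|\Theta^\top x_i|^2\le16nR^2$, the set $I=\{i:|\Theta^\top x_i|\le4R/\sqrt\eta\}$ has at least $(1-\eta)n$ elements. Keep only these observations. By \eqref{eq:curv}, the Hessian in a direction $\Delta$ is at least $K^{-1}e^{-6R/\sqrt\eta}\norm{X_I\Delta}_F^2/n$. Apply Lemma~\ref{lem:design}(a).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:grad}]
Let $\norm\Delta_F=1$. Given $X$, the variable $n\ip{\nabla\hat L_n(\Theta_*)}\Delta$ is a sum of independent centered terms, and the $i$-th term ranges in an interval of length $\sqrt2|\Delta^\top x_i|$. By Hoeffding's inequality, $\ip{\nabla\hat L_n(\Theta_*)}\Delta>u$ with probability at most $e^{-nu^2/16}$. Take a union bound over a $1/2$-net of the unit sphere with at most $5^{dk}$ points.
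\end{proof}

\section{Proof of the main results}\label{app:main}

\subsection{Existence of the MLE}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that $\zeta\in\cC_y$ a.s. By (A2), $\zeta\in\bigcap_j\cC_j=\{0\}$ a.s., and so $(B,A)=0$. By continuity and homogeneity,
\begin{equation}\label{eq:pos}
\E\dist^2(\zeta,\cC_y)\ge c\norm{(B,A)}_F^2 .
\end{equation}
Taking $M=I_k$ gives $\kappa_*>0$.

For the upper bound, note that $\omega_1\in\cC_1$ and $-\omega_1\in\cC_j$ for $j\ne1$. Take $B=0$ and $A=e_1\omega_1^\top$, where $e_1$ is the first basis vector. Take $v=\ip g{e_1}_-\,e_1$ if $y=1$, and $v=-\ip g{e_1}_+\,e_1$ otherwise. Lemma~\ref{lem:dual} gives $\kappa_*\le1/2$.

(i) Let $a=\max_j\ip{\omega_j-\omega_y}z$. Then $z+a\omega_y\in\cC_y$, so $\ell(y,z)\ge a\ge\dist(z,\cC_y)$. Lemma~\ref{lem:below} gives $\hat L_n(\Theta)\ge c\norm\Theta_F$, and Lemma~\ref{lem:loc} gives existence and the bound on the norm. The design has full column rank, so $\hat L_n$ is strictly convex by \eqref{eq:curv}, and the minimizer is unique.

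(ii) We may assume that $\kappa<1$. By Lemmas~\ref{lem:merge} and~\ref{lem:above}, w.o.p.\ there is $\Theta$ such that $\ip{\omega_{y_i}-\omega_l}{\Theta^\top x_i}$ is zero for $l\sim y_i$ and positive for $l\not\sim y_i$. This matrix separates the sample. There are at least two groups, so $\hat L_n(\Theta'+\Theta)<\hat L_n(\Theta')$ for every $\Theta'$, and no minimizer exists.
\end{proof}

\subsection{The threshold for random labels}

\begin{proof}[Proof of Theorem~\ref{th:null}]
By Lemma~\ref{lem:delta}, $\delta_K=\E\dist^2(g,\cC_1)$. Put $\kappa_0=\delta_K/k\le1$. Let $u(y,g)$ be the projection of $g$ on the polar cone $\cC_y^\circ$, so that $g-u(y,g)$ is its projection on $\cC_y$.

Permutations of the labels act on $\R^k$ by orthogonal maps. They fix no nonzero vector, and only scalar matrices commute with all of them. The pair $(y,g)$ is invariant in law and $u$ is equivariant. Since $\E|u|^2=\E\ip gu=\delta_K$, we get
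\begin{equation}\label{eq:sym}
\E u=0,\qquad\E uu^\top=\E gu^\top=\kappa_0I_k .
\end{equation}

\textbf{Upper bound.} Take $B=0$, $A=I_k$ and $v=-u(y,g)$. Lemma~\ref{lem:dual} gives $\kappa_*\le\kappa_0$. Replacing $v$ by $v+\eps\omega_y$ gives a margin configuration in which every label forms its own group, with a level arbitrarily close to $\kappa_0$. Lemma~\ref{lem:above} then gives strict separation for every $\kappa>\kappa_0$.

\textbf{Lower bound.} Let $\kappa<\kappa_0$, and suppose that $z=B^\top s+A^\top(g+v)\in\cC_y$ a.s., with $v=v(y,s,g)$ and $\E vv^\top\preceq\kappa I_k$. We show that $(B,A)=0$.

Let $g'$ be an independent copy of $g$. For $R\in\R^{k\times k}$ with $\norm R\le1$, set
\[
g_R=R^\top g+(I_k-R^\top R)^{1/2}g',\qquad u_R=u(y,g_R).
\]
Then $g_R$ is standard Gaussian and $\E[g\mid y,g_R]=Rg_R$. By \eqref{eq:sym}, $\E gu_R^\top=\kappa_0R$ and $\E su_R^\top=0$.

The map $R\mapsto-\kappa_0^{-1}\E vu_R^\top$ is continuous. By the Cauchy--Schwarz inequality, its values have operator norm at most $\sqrt{\kappa/\kappa_0}<1$. Brouwer's theorem provides a fixed point $R$, with $\norm R<1$. For this $R$ we have $\E(g+v)u_R^\top=0$, hence $\E\ip z{u_R}=0$. Since $\ip z{u_R}\le0$, it vanishes a.s.

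Given $(y,s,g)$, the vector $g_R$ is a nondegenerate Gaussian. The cone $\cC_y$ contains no line, so $g_R$ falls in the interior of $\cC_y^\circ$ with positive probability. There $u_R=g_R$, and $\ip z{u_R}<0$ unless $z=0$. Thus $z=0$ a.s. It follows that
\[
B^\top B+A^\top A=\E[A^\top vv^\top A]\preceq\kappa A^\top A,
\]
and $(B,A)=0$ because $\kappa<1$. By Lemma~\ref{lem:dual}, $\kappa_*\ge\kappa_0$. The values of $\delta_K$ are computed in Lemma~\ref{lem:delta}.
\end{proof}

\subsection{The risk bound}

\begin{proof}[Proof of Theorem~\ref{th:risk}]
Theorem~\ref{th:main}(i) gives the first hypothesis of Lemma~\ref{lem:loc}, with a radius $R\le C$. Lemma~\ref{lem:hess} gives the second, and Lemma~\ref{lem:grad} bounds the gradient. This proves the bound on $\norm{\hat\Theta_n-\Theta_*}_F$. Finally, $\nabla L(\Theta_*)=0$, and $\nabla^2L\preceq I$ by \eqref{eq:curv} since $\E xx^\top=I_d$. Hence $L(\hat\Theta_n)-L(\Theta_*)\le\frac12\norm{\hat\Theta_n-\Theta_*}_F^2$.
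\end{proof}

\section{Proof of the comparison theorem}\label{app:comp}

In this appendix $X\in\R^{n\times d}$ is a standard Gaussian matrix.

\subsection{Adaptive exploration of a Gaussian matrix}

Let $m\le\min(n,d)$, and let $(b_{jt})_{j,t\le m}$ be i.i.d.\ $\mathcal N(0,1)$ variables independent of $X$. We construct orthonormal vectors $u_1,\dots,u_m\in\R^n$ and $w_1,\dots,w_m\in\R^d$. Denote by $P_t$ and $Q_t$ the projections on the orthogonal complements of $u_1,\dots,u_t$ and of $w_1,\dots,w_t$. Let $\cF_0$ be trivial.

At step $t$, choose any $\cF_{t-1}$-measurable unit vector $u_t$ orthogonal to the previous ones. Then set
\[
\chi_t=|Q_{t-1}X^\top u_t|,\qquad w_t=\chi_t^{-1}Q_{t-1}X^\top u_t,\qquad \xi_t=P_tXw_t+\sum_{j\le t}b_{jt}u_j ,
\]
and let $\cF_t$ be generated by $\cF_{t-1}$, $\chi_tw_t$ and $\xi_t$. Let $\sU,\sW,\Xi$ be the matrices with columns $u_t,w_t,\xi_t$.

\begin{lemma}\label{lem:explore}
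For any such choice of the vectors $u_t$:
\begin{enumerate}
\item[(a)] $Xw_t$ and $X^\top u_t$ are $\cF_t$-measurable, and $X^\top u_t\in\operatorname{span}(w_1,\dots,w_t)$;
\item[(b)] $\Xi$ is a standard Gaussian matrix;
\item[(c)] $\rho:=\norm{X\sW-\Xi-\sqrt d\,\sU}$ satisfies $\E\rho\le5\sqrt m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show by induction that, given $\cF_t$, the matrix $X_t=P_tXQ_t$ is standard Gaussian in the space of matrices of the form $P_tYQ_t$. Condition on $\cF_{t-1}$. The vector $\chi_tw_t=X_{t-1}^\top u_t$ is standard Gaussian in the range of $Q_{t-1}$, and it is independent of $P_tX_{t-1}$. In particular $\chi_t^2$ has the $\chi^2(d-t+1)$ law. Condition also on $\chi_tw_t$. Then $P_tX_{t-1}$ splits into the independent standard Gaussian parts $P_tXw_t$ and $X_t$. This proves the induction step. It also shows that $\xi_t\sim\mathcal N(0,I_n)$ is independent of $\cF_{t-1}$, which gives (b).

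By construction,
\[
X^\top u_t=\chi_tw_t+\sum_{j<t}\ip{Xw_j}{u_t}w_j .
\]
Hence $\ip{u_j}{Xw_t}=0$ for $j<t$ and $\ip{u_t}{Xw_t}=\chi_t$, so that
\[
Xw_t=P_t\xi_t+\chi_tu_t=\xi_t+\chi_tu_t-\sum_{j\le t}b_{jt}u_j .
\]
These two identities give (a) by induction. They also give $\rho\le\max_t|\chi_t-\sqrt d|+\norm{(b_{jt}\mathbf 1_{j\le t})}$. By Jensen's inequality, the last norm has mean at most $\E\norm{(b_{jt})}\le2\sqrt m$. Finally, $\E(\chi_t-\sqrt{d-t+1})^2\le2$ and $\sqrt d-\sqrt{d-t+1}\le\sqrt m$. The maximum therefore has mean at most $\sqrt{2m}+\sqrt m$.
\end{proof}

We take $m=Nk$ and proceed in $N$ blocks of $k$ steps. If $V\in\R^{n\times k}$ is $\cF_{(t-1)k}$-measurable, the Gram--Schmidt procedure lets us choose the $t$-th block so that the columns of $V$ lie in $\operatorname{span}(u_1,\dots,u_{tk})$. We then say that block $t$ \emph{queries} $V$. By (a), $X^\top V$ is $\cF_{tk}$-measurable and its columns lie in $\operatorname{span}(w_1,\dots,w_{tk})$.

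\subsection{Proof of Theorem~\ref{th:comp}}

The difference $\Phi-\Psi$ is a $\sqrt2$-Lipschitz function of $(X,G)$. By Gaussian concentration, it is enough to prove that
\[
|\E\Phi-\E\Psi|\le C_0\Delta_n,\qquad\Delta_n=\sqrt k\,(n\log(en))^{1/4}.
\]
Let $N=\lfloor k^{-1}\sqrt{n/\log(en)}\rfloor$. If $N=0$, then $\Delta_n\ge\sqrt n$, and the claim follows from $|\Phi-\Psi|\le\norm X+\norm G+\sqrt d$. Assume that $N\ge1$, and set $m=Nk$. Then
\begin{equation}\label{eq:scales}
k\le m\le\sqrt n\le d,\qquad \sqrt{n/N}\le\sqrt2\,\Delta_n,\qquad\sqrt{mk\log(en)}\le\Delta_n .
\end{equation}
Define
\[
\psi(A)=\E\min_{\norm V\le1}F\big((G+\sqrt d\,V)A\big),\qquad\phi=\min_{\norm A_F\le1}\psi(A).
\]
Clearly $\E\Psi\le\phi$. Lemma~\ref{lem:net}, with $k$ in place of $m$, gives $\E\Psi\ge\phi-C_0\Delta_n$. It remains to compare $\E\Phi$ with $\phi$. Subgradients and minimizers below are chosen of least norm, so that they are Borel functions of their arguments.

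\textbf{First step: lower bound on $\E\Phi$.} Let $\mu=(nN)^{-1/2}$ and $W_1=0$. For $t\le N$, take $V_t\in\partial F(XW_t)$, and let $W_{t+1}$ be the projection of $W_t-\mu X^\top V_t$ on the Frobenius unit ball. Let block $t$ query $V_t$. This is legitimate. Indeed, the projection is a rescaling, so by induction $W_t$ is $\cF_{(t-1)k}$-measurable with columns in $\operatorname{span}(w_1,\dots,w_{(t-1)k})$, and $XW_t$ is $\cF_{(t-1)k}$-measurable.

If $W^*$ attains $\Phi$, then, as $\norm{V_t}_F\le1$,
\[
\norm{W_{t+1}-W^*}_F^2\le\norm{W_t-W^*}_F^2-2\mu\big(F(XW_t)-\Phi\big)+\mu^2\norm X^2 .
\]
Sum over $t$, and use convexity and $\E\norm X^2\le5n$. The average $\bar W=N^{-1}\sum_{t\le N}W_t$ satisfies
\[
\E F(X\bar W)\le\E\Phi+3\sqrt{n/N}.
\]
Write $\bar W=\sW\bar a$, with $\bar a\in\R^{m\times k}$ and $\norm{\bar a}_F\le1$. Since $\norm\sU=1$,
\[
F(X\bar W)\ge h(\bar a,\Xi)-\rho,\qquad\text{where}\quad h(a,\Xi)=\min_{Y\in\R^{n\times m},\ \norm Y\le1}F\big((\Xi+\sqrt d\,Y)a\big).
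\]
A deterministic $a$ in the unit ball factors as $a=OA$, where $O\in\R^{m\times k}$ has orthonormal columns and $\norm A_F\le1$. The matrix $\Xi O$ has the law of $G$, and $\norm{YO}\le1$. Hence $\E h(a,\Xi)\ge\psi(A)\ge\phi$. Lemma~\ref{lem:net} makes this uniform in $a$, and we obtain
\[
\E\Phi\ge\phi-C_0\sqrt{mk\log(en)}-5\sqrt m-3\sqrt{n/N}.
\]

\textbf{Second step: upper bound on $\E\Phi$.} Fix $A$ attaining $\phi$, and let
\[
f(Z)=\min_{\norm V\le1}F(Z+\sqrt d\,VA).
\]
This function is convex and $1$-Lipschitz, and $\E f(GA)=\phi$.

We run a new exploration, starting from $V_1=0$. For $t\le N$, let block $t$ query $V_t$, and put $a_t=\sU^\top V_t$. Then $V_t=\sU a_t$ and $\norm{a_t}\le1$. The rows of $a_t$ beyond the first $tk$ vanish, so $\Xi a_t$ is $\cF_{tk}$-measurable. Let $V_{t+1}$ attain the minimum that defines $f(\Xi a_tA)$.

The matrix $\bar W=N^{-1}\sum_{t\le N}\sW a_tA$ lies in the Frobenius unit ball. Up to an error of Frobenius norm at most $\rho$, the product $X\bar W$ equals
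\[
\frac1N\sum_{t=1}^N(\Xi a_t+\sqrt d\,V_t)A=\frac1N\sum_{t=1}^N(\Xi a_t+\sqrt d\,V_{t+1})A-\frac{\sqrt d}N\,V_{N+1}A .
\]
Since $F$ is convex and $1$-Lipschitz,
\[
\Phi\le F(X\bar W)\le\frac1N\sum_{t=1}^Nf(\Xi a_tA)+\frac{\sqrt d}N+\rho .
\]
For a deterministic $a$ with $\norm a\le1$, the rows of $\Xi aA$ are i.i.d.\ centered Gaussian vectors with covariance $A^\top a^\top aA\preceq A^\top A$. Adding an independent centered Gaussian matrix and using Jensen's inequality gives $\E f(\Xi aA)\le\E f(GA)=\phi$. Apply Lemma~\ref{lem:net} to $(b,\Xi)\mapsto f(\Xi b)$ on the set $\{aA:\norm a\le1\}$. We obtain
\[
\E\Phi\le\phi+C_0\sqrt{mk\log(en)}+\sqrt n/N+5\sqrt m .
\]
By \eqref{eq:scales}, the error terms in both steps are at most $C_0\Delta_n$. \qed

\section{Technical lemmas and calculations}\label{app:tech}

We use the following bounds from \cite[Theorem II.13]{DS}. Let $Y\in\R^{p\times q}$ be standard Gaussian, with $q\le p$. Then $\E\norm Y\le\sqrt p+\sqrt q$. Moreover, each of the events $\norm Y>\sqrt p+\sqrt q+t$ and $s_{\min}(Y)<\sqrt p-\sqrt q-t$ has probability at most $e^{-t^2/2}$.

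\begin{lemma}\label{lem:net}
Let $m\le n$, let $\Xi\in\R^{n\times m}$ be standard Gaussian, and let $\mathcal B$ be a subset of the Frobenius unit ball of $\R^{m\times k}$. Suppose that $h(a,\Xi)$ is $1$-Lipschitz in $\Xi$ and $(\norm\Xi+\sqrt n)$-Lipschitz in $a\in\mathcal B$, for the Frobenius norms. Then
\[
\E\sup_{a\in\mathcal B}|h(a,\Xi)-\E h(a,\Xi)|\le C_0\sqrt{mk\log(en)} .
\]
\end{lemma}

\begin{proof}
Take an $n^{-1/2}$-net of $\mathcal B$ with at most $(3\sqrt n)^{mk}$ points. By Gaussian concentration, the expected maximum over the net is at most $C_0\sqrt{mk\log(en)}$. Passing from the net to $\mathcal B$ costs at most $2n^{-1/2}\E(\norm\Xi+\sqrt n)\le6$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:design}]
(a) The Gaussian columns of $X$ form a matrix of norm at most $3\sqrt n$ w.o.p., and an intercept adds at most $\sqrt n$.

Put $\theta=1-\sqrt\kappa$. Choose $\eta\in(0,1/2)$ such that $\sqrt{1-2\eta}\ge1-\theta/4$ and $\eta\log(e/\eta)\le\theta^2/64$. There are at most $e^{\theta^2n/64}$ sets $I$ with $|I|\ge(1-\eta)n$. For each of them, project the Gaussian columns of $X_I$ orthogonally to the all-ones vector. This gives a standard Gaussian matrix with $|I|-1\ge(1-2\eta)n$ rows. Its least singular value is at least $\theta\sqrt n/2$, except with probability $e^{-\theta^2n/32}$. A union bound proves (a) when there is no intercept.

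With an intercept, write a column of $\Theta$ as $(b,w)$, and let $\nu$ be the norm of its image by $X_I$. The preceding bound gives $\nu\ge\theta\sqrt n|w|/2$. Also $\sqrt{|I|}\,|b|\le\nu+3\sqrt n|w|\le(1+6/\theta)\nu$. This proves (a) with a smaller constant.

(b) Remove the $\lfloor\eta n\rfloor$ longest rows of $Z=X\Theta$, and let $I$ index the others. Each remaining row has norm at most $\norm Z_{2,1}/\lfloor\eta n\rfloor$. Hence $\norm{Z_I}_F^2\le\norm Z_{2,1}^2/\lfloor\eta n\rfloor$, and (b) follows from (a) after decreasing $c_*$.

(c) The kernel of $\tilde X^\top$ is a uniformly distributed subspace of dimension $n-\tilde d\le\kappa n$. It has the law of the range of a standard Gaussian matrix $Y$ with $n-\tilde d$ columns. For $U=Y\Theta$, parts (a) and (b) give $\norm U_{2,1}\ge c_*n\norm\Theta_F\ge(c_*/4)\sqrt n\norm U_F$. Decrease $c_*$ once more.
\end{proof}

\begin{lemma}\label{lem:delta}
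We have $\delta_K=\E\dist^2(g,\cC_1)$. Moreover $\delta_2=1/2$, $\delta_3=5/6$, and $\delta_K\sim2\log K$.
\end{lemma}

\begin{proof}
The map $z\mapsto(\ip{\omega_j}z)_j$ is an isometry from $\R^k$ onto the vectors of $\R^K$ with zero sum. The cone $\{a\in\R^K:a_1\ge a_j\text{ for all }j\}$ is invariant under addition of constant vectors. Among its points with $a_1=t$, the closest to $(g_1,\dots,g_K)$ has $a_j=\min(g_j,t)$ for $j\ge2$. This proves the identity.

The distance from $g$ to $\cC_1$ is the length of the projection of $g$ on $\cC_1^\circ$. For $K=2$ this cone is a half-line, so $\delta_2=1/2$. For $K=3$ it is a planar wedge of angle $\pi/3$, spanned by $\omega_2-\omega_1$ and $\omega_3-\omega_1$. The interior contributes $2\cdot\frac16$ and each of the two edges contributes $\frac14$, so $\delta_3=5/6$.

For $t\ge0$ we have $\E(g_j-t)_+^2\le\frac12e^{-t^2/2}$. Taking $t=\sqrt{2\log K}$ gives $\delta_K\le2\log K+3/2$. Conversely, fix $\eps\in(0,1)$ and let $t_0=\sqrt{2(1-\eps)\log K}$. With probability tending to one, at least $K^{\eps/2}$ of the variables $g_2,\dots,g_K$ exceed $t_0+1$. On this event, the minimized expression is at least $K^{\eps/2}$ for $t\le t_0$, and at least $(t_0-g_1)_+^2$ for $t>t_0$. Hence $\delta_K\ge(1-o(1))\,t_0^2$, and $\eps$ is arbitrary.
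\end{proof}

\end{document}
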